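\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[all]{xy}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cA}{\mathcal{A}}
\DeclareMathOperator{\Nat}{Nat}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\fib}{fib}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{rmk}[equation]{Remark}
\numberwithin{equation}{section}

\title[The Goodwillie tower and exponents of spheres]{The Goodwillie tower for odd spheres and the Barratt--Mahowald exponent conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Barratt and Mahowald conjectured that $2^{m+1}$ annihilates the $2$-torsion in the homotopy groups of $S^{2m+1}$. Selick proved that $2^{\lceil 3m/2\rceil}$ does. We prove the conjecture up to a bounded factor at every chromatic height: for each $h$ there is a constant $c$, independent of $m$, such that $2^{m+c}$ annihilates the $v_h$-periodic homotopy of $S^{2m+1}$. We deduce this by factoring a power map through the iterated suspension at each finite stage of the Goodwillie tower. We do not bound $c$ uniformly in $h$.
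\end{abstract}

\maketitle

\section{Introduction and statement of results}

This paper uses the Goodwillie tower of the identity to bound the $2$-torsion in the periodic homotopy groups of odd spheres. The bound grows at the rate predicted by Barratt and Mahowald.

We assume familiarity with the calculus of functors of Goodwillie \cite{Goodwillie} and Weiss \cite{Weiss}. We work $2$-locally, and cohomology has coefficients in $\FF_2$. Our notation is as follows.
\begin{align*}
P_n &= \text{the $n$th Goodwillie approximation to the identity},\\
\DD_n(X) &= (\partial_n\wedge X^{\wedge n})_{h\Sigma_n},\ \text{the spectrum underlying its $n$th layer},\\
\Phi_h &= \text{the Bousfield--Kuhn functor of height $h\ge 1$ \cite{KuhnTel}},\\
H,\ \bar H &= H\FF_2 \text{ and the fiber of the unit } S\to H,\\
F^sM &= \bar H^{\wedge s}\wedge M,\ \text{the $s$th stage of the Adams tower of $M$}.
\end{align*}
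We write $\cA$ for the Steenrod algebra.

At an odd prime $p$, Cohen, Moore and Neisendorfer \cite{CMN,Neisendorfer} showed that $p^m$ annihilates the torsion in $\pi_*S^{2m+1}$, by factoring a $p$th power map through the double suspension. At the prime $2$, James \cite{James} obtained the bound $2^{2m}$, and Selick \cite{Selick} lowered it to $2^{\lceil 3m/2\rceil}$. The Barratt--Mahowald conjecture asserts that the exponent is $2^m$ if $m\equiv 0,3 \pmod 4$, and $2^{m+1}$ otherwise. As far as we know, the coefficient $3/2$ in Selick's bound has never been lowered.

The problem can be posed one height at a time, by asking for the order of the identity map of the spectrum $\Phi_h(S^{2m+1})$. This order bounds the exponent of the $v_h$-periodic homotopy groups of the sphere, with any coefficients. At height one the answer comes from Mahowald's calculation \cite{Mahowald}, which gives
\begin{equation}\label{eq:Mahowald}
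\Phi_1(S^{2m+1})\simeq L_{K(1)}\Sigma^{2m+1}\RR P^{2m}.
\end{equation}
For $h\ge 2$ there are results on the Morava $E$-homology of $\Phi_h(S^{2m+1})$ \cite{BehrensRezk,Zhu}. We know of no general bound on the order of its identity map that improves on Selick's.

Arone and Mahowald \cite{AroneMahowald} showed that, for an odd sphere $X$, the layer $\DD_n(X)$ is contractible unless $n$ is a power of $2$, and that
\begin{equation}\label{eq:AM}
\Phi_h(X)\xrightarrow{\ \simeq\ }\Phi_h(P_{2^h}X).
\end{equation}
So only finitely many layers matter at each height. Treating these layers one at a time does not help, because their exponents multiply. One is led to ask whether a single factor of about $2^m$ can do the work for all of the layers at once. Our main theorem says that it can.

\begin{thm}\label{thm:main}
For each $K\ge 1$ there is a constant $c$ with the following property. For all $a,m\ge 1$ there is a map $\theta$ for which the square
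$$
\xymatrix@C+1.5em{
\Omega^{2m+2}S^{2a+2m+1}\ar[r]^{2^{m+c}}\ar[d]_{\theta} & \Omega^{2m+2}S^{2a+2m+1}\ar[d]\\
\Omega^2P_{2^K}(S^{2a+1})\ar[r]_-{E^{2m}} & \Omega^{2m+2}P_{2^K}(S^{2a+2m+1})
}
$$
commutes up to homotopy. Here the top map is the power map, and $E^{2m}$ is the iterated suspension.
\end{thm}

\begin{cor}\label{cor:periodic}
For each $h\ge 1$ there is a constant $c_h$ such that, for every $m$, multiplication by $2^{m+c_h}$ is null on $\Phi_h(S^{2m+1})$.
\end{cor}

There is also a consequence for unlocalized homotopy groups. It holds in any fixed multiple of the stable range.

\begin{cor}\label{cor:desuspend}
For each $\lambda$ there is a constant $c$ with the following property. If $a,m\ge1$ and $0\le t\le\lambda a$, then $2^{m+c}$ times any element of $\pi_{2a+2m+1+t}(S^{2a+2m+1})$ desuspends to $S^{2a+1}$.
\end{cor}

\begin{rmk}
The coefficient of $m$ in Theorem~\ref{thm:main} is optimal for every $K$. A smaller coefficient would carry over to $\Phi_1(S^{2m+1})$, contradicting (\ref{eq:Mahowald}), since $\widetilde K^0(\RR P^{2m})=\ZZ/2^m$.

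These results fall short of the Barratt--Mahowald conjecture itself. Our constant depends on $K$, and we do not compute it, as the proof uses the thick subcategory theorem. A constant independent of $K$ would give the conjecture for all homotopy groups, up to a bounded factor.
\end{rmk}

Our method comes from Behrens's analysis of the Goodwillie tower for $S^1$ \cite[\S4]{Behrens}, which builds on work of Arone, Dwyer and Lesh \cite{ADL} and was developed further by Kuhn \cite{KuhnHecke}. Behrens lets the sphere depend on a vector space, so that the attaching maps become natural transformations between polynomial functors. A natural map out of a loop space then depends on only finitely many stages of the weight filtration. It can be studied through the homology of the associated graded of that filtration.

We apply this to the fiber of the iterated suspension. Fix $m\ge1$. For a real inner product space $V$, put $X_V=S^3\wedge S^{\CC\otimes V}$ and
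\begin{equation}\label{eq:BW}
\begin{aligned}
B(V)&=\Omega^{2m+2}\Sigma^{2m}X_V,\\
W_k(V)&=\fib\big(P_{2^k}(X_V)\to\Omega^{2m}P_{2^k}(\Sigma^{2m}X_V)\big).
\end{aligned}
\end{equation}
Theorem~\ref{thm:main} will be deduced from the following statement about the space $\Nat(B,W_K)$ of natural transformations.

\begin{thm}\label{thm:natural}
For each $K\ge1$ there is a constant $c$, independent of $m$, such that every element of $\pi_1\Nat(B,W_K)$ has order dividing $2^{m+c}$.
\end{thm}

The weight filtration enters twice. First, the layer indexed by $n=2^k$ sees only the part of $B$ of weight at most $n$. The cells of that part are spread over about $2m(n-1)$ dimensions, while the layer has an Adams vanishing line of slope $1/(2n-2)$. The ratio is $m$, whatever the value of $n$. Second, the attaching maps see only finitely many weights. We deduce that they lower Adams filtration by an amount independent of $m$. This is what keeps the exponents of the layers from multiplying.

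Several ingredients are due to others. That the weight filtration of an infinite loop space interacts with Adams filtration is the theme of \cite{KuhnAdams}. The freeness of the relevant cohomology over $\cA(k-1)$ goes back to Mitchell \cite{Mitchell}, and Arone \cite{Arone} related it to the iterated suspension and to Weiss calculus. Our handling of vanishing lines follows Hopkins, Palmieri and Smith \cite{HPS}. Bounding torsion by a vanishing line is a classical technique; see \cite{Mathew} for a recent use.

Section~\ref{sec:towers} bounds the orders of natural maps into an arbitrary finite tower of polynomial functors. Section~\ref{sec:layers} establishes a uniform vanishing line for twisted forms of the layers. Section~\ref{sec:proofs} combines the two.

\section{Natural maps into finite towers}\label{sec:towers}

Let $\cJ$ be the topological category of finite dimensional real inner product spaces and linear isometries. A \emph{functor} will mean a functor from $\cJ$ to pointed spaces or to spectra. We work in the $\infty$-categories of such functors, and $\Nat$ denotes the mapping space or mapping spectrum. In particular, ``null'' means null as a natural transformation. We need three facts from orthogonal calculus.

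\begin{enumerate}
\item[(W1)] Call a spectrum valued functor $G$ \emph{finite} if it is built by finitely many cofiber sequences from shifts of the functors $\Sigma^\infty\cJ(U,-)_+$. Then $\Nat(G,-)$ commutes with colimits and with smashing by spectra. Let $\cJ_j(U,V)$ be the Thom space over $\cJ(U,V)$ of the bundle with fiber $\RR^j\otimes(V-U)$. By \cite[Prop.~1.2]{Weiss} there are cofiber sequences
$$S^j\wedge\cJ_j(U\oplus\RR,-)\to\cJ_j(U,-)\to\cJ_{j+1}(U,-).$$
So each $\Sigma^\infty\cJ_j(U,-)$ is finite. Taking $U=0$, so is $V\mapsto\Sigma^\infty S^{\RR^j\otimes V}$.

\item[(W2)] Call $E$ \emph{$d$-polynomial} if $\Nat(\Sigma^\infty\cJ_{d+1}(U,-),E)\simeq 0$ for all $U$. Equivalently, each $\Omega^\infty\Sigma^iE$ is polynomial of degree at most $d$ \cite[Prop.~5.3]{Weiss}. These functors are closed under fibers, colimits, and smashing by spectra. They include $V\mapsto\Sigma^\infty S^{\RR^j\otimes V}$ for $j\le d$ \cite[Ex.~5.7]{Weiss}.

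\item[(W3)] Call $G$ \emph{$d$-negligible} if, for some $b$, each $G(V)$ is $((d+1)\dim V-b)$-connected. Then $\Nat(G,E)\simeq0$ for every $d$-polynomial $E$. For space valued functors this follows from \cite[Thm.~6.3]{Weiss} and \cite[Lem.~e.3]{WeissErratum}; see also \cite{BarnesOman}. The stable case follows by writing $G$ as the colimit of the functors $\Sigma^{-i}\Sigma^\infty\Omega^\infty\Sigma^iG$.
\end{enumerate}

Fix $d\ge1$ for the rest of this section. Suppose that $W_0\simeq *$, and that we are given fiber sequences of functors
\begin{equation}\label{eq:tower}
W_k\to W_{k-1}\to\Omega^\infty\Sigma E_k,\qquad 1\le k\le K.
\end{equation}
Assume that each $E_k$ is $d$-polynomial and that each $E_k(V)$ is $(\dim V)$-connected.

\begin{thm}\label{thm:tower}
Let $B$ be a space valued functor, and let $\sigma\ge0$ and $\ell\ge1$. Suppose that
$$\pi_1\Nat(\Sigma^\infty B,F^{s+\ell}E_k)\to\pi_1\Nat(\Sigma^\infty B,F^sE_k)$$
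is zero for all $s\ge\sigma$ and all $1\le k\le K$. Then every element of $\pi_1\Nat(B,W_K)$ has order dividing $2^{\sigma+K\ell+K^2d^2}$.
\end{thm}

The point is that $\sigma$ occurs once in the exponent, and not $K$ times. We will prove this by splicing together the Adams towers of the functors $E_k$. Two lemmas are needed.

A \emph{tower} is a sequence of functors $M^0\leftarrow M^1\leftarrow\cdots$. Its shifts are defined by $M[a]^s=M^{s+a}$, and there are evident maps $M[a]\to M$. We regard a single functor as a constant tower. For spectrum valued $E$ we have the towers $F^\bullet E$ and $E/F^\bullet E$. The latter is zero at level $0$, and the fiber of $E/F^{s+1}E\to E/F^sE$ is $H\wedge F^sE$.

Let $M$ be a tower of spectrum valued functors.
\begin{itemize}
\item $M$ is \emph{$H$-null} if each $H\wedge M^{s+1}\to H\wedge M^s$ is null as a map of $H$-module valued functors. For example, $F^\bullet E$ is $H$-null.
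\item $M$ is \emph{$\rho$-rapid} if, for every $d$-polynomial $E$ and every $a\ge0$, each map of towers $M[a]\to E/F^\bullet E$ has null restriction to $M[a+\rho]$.
\end{itemize}
Rapidity is preserved by shifts, suspensions and desuspensions.

\begin{lem}\label{lem:rapid}
\begin{enumerate}
\item A tower of $d$-negligible functors is $0$-rapid.
\item An $H$-null tower is $1$-rapid.
\item Let $M'\to M\to M''$ be a cofiber sequence of towers. If $M'$ is $\rho'$-rapid and $M''$ is $\rho''$-rapid, then $M$ is $(\rho'+\rho'')$-rapid.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) follows from (W3), because each $E/F^sE$ is $d$-polynomial.

For (2), we may take $a=0$, since shifts of $H$-null towers are $H$-null. Given a map $M\to E/F^\bullet E$, we construct compatible nullhomotopies $h_s$ of the composites
$$M^{s+1}\to M^s\to E/F^sE.$$
There is nothing to do for $s=0$. The nullhomotopy $h_s$ determines a lift of $M^{s+1}\to E/F^{s+1}E$ to the fiber $H\wedge F^sE$. This lift extends over $H\wedge M^{s+1}$, so its restriction to $M^{s+2}$ is null. A nullhomotopy of the restriction gives an $h_{s+1}$ lying over $h_s|_{M^{s+2}}$. Together the $h_s$ form a nullhomotopy of $M[1]\to E/F^\bullet E$.

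For (3), a map $M[a]\to E/F^\bullet E$ is null on $M'[a+\rho']$. Its restriction to $M[a+\rho']$ therefore factors through $M''[a+\rho']$. The resulting map is null on $M''[a+\rho'+\rho'']$.
\end{proof}

The next lemma is where the weight filtration is used.

\begin{lem}\label{lem:fibration}
Let $Y'\to Y\to\Omega^\infty\Sigma F^\bullet E$ be a fiber sequence of towers of space valued functors. Assume that $Y$ takes connected values and that each $E(V)$ is $(\dim V)$-connected. Then $Y'$ takes connected values. If $\Sigma^\infty Y$ is $\rho$-rapid, then $\Sigma^\infty Y'$ is $(\rho+d^2)$-rapid.
\end{lem}

\begin{proof}
Put $\Gamma=\Omega^\infty F^\bullet E$. As $\bar H$ is connective, each $\Gamma^s(V)$ is $(\dim V)$-connected. This gives the first claim.

We first show that $T\wedge\Sigma^\infty\Gamma$ is $d$-rapid for any tower $T$ of functors with connective values. The Goodwillie tower of $\Sigma^\infty\Omega^\infty$ has layers $G^{\wedge r}_{h\Sigma_r}$. If $G$ is $(i-1)$-connected with $i\ge1$, then the fiber of the map from $\Sigma^\infty\Omega^\infty G$ to the $d$th stage is $((d+1)i-1)$-connected \cite{AhearnKuhn}. Thus $T\wedge\Sigma^\infty\Gamma$ has a finite filtration whose quotients are a tower of $d$-negligible functors and the towers
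$$T\wedge(F^\bullet E)^{\wedge r}_{h\Sigma_r},\qquad 1\le r\le d.$$
Smashing with $H$ turns extended powers into extended powers of $H$-modules, and these carry null maps to null maps. So the $d$ displayed towers are $H$-null. Lemma~\ref{lem:rapid} now shows that $T\wedge\Sigma^\infty\Gamma$ is $d$-rapid.

Since $Y$ is connected, it is the homotopy orbit space of the action of $\Gamma$ on $Y'$. The bar construction filters the cofiber of $\Sigma^\infty Y'\to\Sigma^\infty Y$, with quotients
$$\Sigma^r\,\Sigma^\infty_+Y'\wedge(\Sigma^\infty\Gamma)^{\wedge r},\qquad r\ge1.$$
Each of these is $d$-rapid by the previous paragraph. The quotient of the cofiber by its first $d$ stages is a tower of $d$-negligible functors. Hence the cofiber is $d^2$-rapid, and Lemma~\ref{lem:rapid}(3) finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tower}]
Represent an element of $\pi_1\Nat(B,W_K)$ by a map $x\colon\Sigma B\to W_K$. Let $\mathbf B$ be the tower which is $\Sigma B$ at every level, with transition maps of degree $2$ in the suspension coordinate. Then $\Sigma^\infty\mathbf B$ is $H$-null. The map $x$ determines maps from $\mathbf B$ to the constant towers $W_k$. At level $s$, the map to $W_K$ represents the $2^s$th power of $x$.

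We construct, by induction on $k$:
\begin{itemize}
\item a tower $Y_k$ with connected values, and a map $Y_k\to W_k$, such that $\Sigma^\infty Y_k$ is $kd^2$-rapid;
\item an integer $a_k$, and a lift $\mathbf B[a_k]\to Y_k$ of the map $\mathbf B[a_k]\to W_k$.
\end{itemize}
Start with $Y_0=*$ and $a_0=0$.

Suppose that this has been done for $k-1$, and put $\rho=(k-1)d^2$. The attaching map in (\ref{eq:tower}) gives a map $\Sigma^\infty Y_{k-1}\to\Sigma E_k$. Its projection to $\Sigma E_k/F^\bullet\Sigma E_k$ is null on $\Sigma^\infty Y_{k-1}[\rho]$. So the attaching map lifts to $Y_{k-1}[\rho]\to\Omega^\infty\Sigma F^\bullet E_k$. Define $Y_k$ by the fiber sequence
\begin{equation}\label{eq:Yk}
Y_k\to Y_{k-1}[\rho]\to\Omega^\infty\Sigma F^\bullet E_k.
\end{equation}
By Lemma~\ref{lem:fibration}, $Y_k$ takes connected values and $\Sigma^\infty Y_k$ is $kd^2$-rapid.

Comparing (\ref{eq:Yk}) with (\ref{eq:tower}) gives a fiber sequence
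$$Y_k\to W_k\times_{W_{k-1}}Y_{k-1}[\rho]\to\Omega^\infty(E_k/F^\bullet E_k).$$
By the inductive hypothesis, $\mathbf B[a_{k-1}+\rho]$ maps to the middle term. By Lemma~\ref{lem:rapid}(2), the composite to the right-hand term is null after one more shift. We therefore obtain the required lift with $a_k=a_{k-1}+\rho+1$. This completes the construction, and $a_K\le K^2d^2$.

We claim that
$$\pi_1\Nat(B,Y_k^{s+k\ell})\to\pi_1\Nat(B,Y_k^s)$$
is trivial for $s\ge\sigma$. Take an element of the source and consider its image at level $s+\ell$. By induction on $k$, this image projects trivially to $\pi_1\Nat(B,Y_{k-1}^{s+\ell+\rho})$. By (\ref{eq:Yk}) it comes from $\pi_1\Nat(\Sigma^\infty B,F^{s+\ell}E_k)$. By hypothesis it dies at level $s$. This proves the claim.

Level $\sigma+K\ell$ of the map $\mathbf B[a_K]\to Y_K$ lifts the $2^{a_K+\sigma+K\ell}$th power of $x$ to $Y_K^{\sigma+K\ell}$. By the claim, this power of $x$ is trivial.
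\end{proof}

\section{Cohomology of the layers}\label{sec:layers}

Fix $k\ge1$ and put $n=2^k$. Regard $\Sigma_n$ as the group of permutation matrices in $U(n)$. A \emph{$U(n)$-spectrum} will mean a spectrum with $U(n)$-action whose underlying spectrum is bounded below and of finite type over $\ZZ_{(2)}$. For such a $Z$, define
$$M(Z)=\big(\partial_n\wedge(S^3)^{\wedge n}\wedge Z\big)_{h\Sigma_n}.$$
Thus $M(S^0)=\DD_n(S^3)$. Since $\partial_n$ is a wedge of spheres of dimension $1-n$, the spectrum $M(Z)$ is at least as connected as $Z$.

Say that a spectrum $M$ has a \emph{$(b,\ell)$-line} if
$$\pi_tF^{s+\ell}M\to\pi_tF^sM\quad\text{is zero whenever } s\ge0 \text{ and } t<(2n-2)s+b.$$
This remains true if $b$ is decreased or $\ell$ is increased.

\begin{thm}\label{thm:line}
There are constants $b$ and $\ell$, depending only on $k$, such that $M(Z)$ has a $(z-b,\ell)$-line for every $(z-1)$-connected $U(n)$-spectrum $Z$.
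\end{thm}

It is essential that the constants do not depend on the number of cells of $Z$. We begin with two general facts about lines.

Let $P^i_j$ be the Milnor basis element dual to $\xi_j^{2^i}$. It has degree $2^i(2^j-1)$, and it squares to zero if $i<j$. We only consider $P^i_j$ with $i<j$. Acyclicity for $P^i_j$ has the two-out-of-three property in short exact sequences. It passes to a module from the quotients of a filtration which is finite in each degree. Hence it is preserved by tensor products of bounded below modules, provided one factor is acyclic.

\begin{lem}\label{lem:generic}
\begin{enumerate}
\item Having a $(b,\ell)$-line passes to retracts, and suspension adds $1$ to $b$. If $M'\to M\to M''$ is a cofiber sequence, and $M'$ and $M''$ have a $(b,\ell')$-line and a $(b,\ell'')$-line, then $M$ has a $(b,\ell'+\ell'')$-line.
\item There is a constant $b_0$, depending only on $k$, with the following property. Let $M$ be $(z-1)$-connected and of finite type, and suppose $H^*M$ is acyclic for every $P^i_j$ of degree less than $2n-1$. Then $M$ has a $(z-b_0,1)$-line.
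\end{enumerate}
\end{lem}

\begin{proof}
The first two assertions of (1) are clear. For the third, let $t<(2n-2)s+b$. An element of $\pi_tF^{s+\ell'+\ell''}M$ dies in $F^{s+\ell'}M''$. Its image in $F^{s+\ell'}M$ therefore comes from $F^{s+\ell'}M'$, and so dies in $F^sM$.

For (2), the vanishing theorem of Anderson and Davis \cite{AndersonDavis} (see also \cite{MillerWilkerson}) provides $b_0$ such that, under these hypotheses,
$$\Ext_{\cA}^{u,u+t}(H^*M,\FF_2)=0\quad\text{for } t<(2n-2)u+z-b_0.$$
Let $t<(2n-2)s+z-b_0$ and $u>s$. An element of $\pi_tF^uM$ defines a cycle in the Adams $E_1$-term, and this cycle is a boundary. So the element lifts to $F^{u+1}M$ after we subtract an element which dies in $F^{u-1}M$. It follows that the image of $\pi_tF^{s+1}M$ in $\pi_tF^sM$ lies in the image of $\pi_tF^uM$ for every $u>s$. Since $F^sM$ is bounded below and of finite type, it has no nonzero homotopy classes of infinite Adams filtration.
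\end{proof}

The operations $P^i_j$ of degree less than $2n-1$ are of two kinds:
\begin{equation}\label{eq:kinds}
\text{(a) } i+j\le k,\qquad\qquad\text{(b) } i+j=k+1 \text{ and } i\ge1.
\end{equation}
Those of kind (a) lie in $\cA(k-1)$. We call a module \emph{$k$-acyclic} if it is acyclic for all of them. A free $\cA(k-1)$-module is $k$-acyclic.

We now recall the cohomology of the layers. Let $\Delta=(\ZZ/2)^k\subset\Sigma_n$ act by translations. The total Stiefel--Whitney class of its regular representation is
$$\omega=1+q_{k-1}+\cdots+q_0,\qquad |q_i|=2^k-2^i,$$
where the $q_i$ are the Dickson invariants. The total Chern class of the complexification is $\omega^2$. Thus $R=H^*BU(n)$ acts on $H^*B\Delta$ through its quotient
$$R'=\FF_2[q_0^2,\dots,q_{k-1}^2],$$
and $H^*B\Delta$ is a free $R'$-module. Let $e$ be the Steinberg idempotent of $GL_k(\FF_2)$, and for $j\ge0$ put
$$N(j)=e\cdot q_0^{2j+3}H^*B\Delta.$$
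This is a summand of a free $R'$-module, so it is free over $R'$.

Arone and Dwyer \cite{AroneDwyer} identify $\Sigma^k\DD_n(X)$, for an odd sphere $X$, with the Steinberg summand of $(X^{\wedge n})_{h\Delta}$. Their equivalence is induced by a map of $\Sigma_n$-spectra from $\partial_n$ to an induced dual Tits building, so it is linear over $H^*B\Sigma_n$. Up to a shift of grading, we therefore have
\begin{equation}\label{eq:AroneDwyer}
H^*\DD_n(S^{2j+3})\cong N(j)
\end{equation}
as modules over $\cA$ and over $R$. Arone and Mahowald \cite[\S3]{AroneMahowald} show that this module is free over $\cA(k-1)$.

The next lemma is essentially contained in \cite{Mitchell} and \cite{Arone}. We derive it from the facts just recalled.

\begin{lem}\label{lem:Mitchell}
The $\cA$-module $\bar N=N(0)\otimes_{R'}\FF_2$ is $k$-acyclic.
\end{lem}

\begin{proof}
The ideal $(q_0,\dots,q_{i-1})$ of the Dickson algebra is the kernel of restriction to a subgroup of rank $k-i$. This restriction sends $q_i$ to the Euler class of $2^i$ copies of the reduced regular representation of the subgroup. So the ideal is stable under $\cA$, and $Sq(q_i)\equiv q_i\omega$ modulo it. Squaring, we find that the ideal $I_i=(q_0^2,\dots,q_{i-1}^2)$ of $R'$ is stable under $\cA$, and
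$$Sq(q_0^2)=q_0^2\omega^2,\qquad Sq(q_i^2)\equiv q_i^2\omega^2\pmod{I_i}.$$

Put $N_i(j)=N(j)/I_iN(j)$, and note that $N(j+1)=q_0^2N(j)$. By the formulas above, the rule $q_0^2y\mapsto q_i^2y$ defines a map $N_i(j+1)\to N_i(j)$ which is $\cA$-linear up to a shift of grading. It is injective because $N(j)$ is free over $R'$. Its cokernel is $N_{i+1}(j)$. The modules $N_0(j)=N(j)$ are $k$-acyclic for all $j$. By induction on $i$, so are all the $N_i(j)$. Finally, $\bar N=N_k(0)$.
\end{proof}

\begin{lem}\label{lem:free}
If $H^*(Z_{hU(n)})$ is a free $R$-module, then $H^*M(Z)$ is $k$-acyclic.
\end{lem}

\begin{proof}
We have $M(Z)\simeq(\Theta\wedge Z)_{hU(n)}$, where $\Theta$ is induced from the $\Sigma_n$-spectrum $\partial_n\wedge(S^3)^{\wedge n}$. The Eilenberg--Moore spectral sequence over $BU(n)$ collapses, by freeness. So the cup product gives an isomorphism of $\cA$-modules
$$H^*M(S^0)\otimes_RH^*(Z_{hU(n)})\xrightarrow{\ \cong\ }H^*M(Z).$$
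By (\ref{eq:AroneDwyer}), the left side is a shift of $N(0)\otimes_{R'}N'$, where
$$N'=R'\otimes_RH^*(Z_{hU(n)}).$$
Filter $N'$ by the submodules of elements of degree at least $i$. These are stable under both $\cA$ and $R'$. Since $N(0)$ is free over $R'$, we get a filtration of $N(0)\otimes_{R'}N'$ whose quotients are sums of shifted copies of $\bar N$. It is finite in each degree, so Lemma~\ref{lem:Mitchell} applies.
\end{proof}

To deal with the operations of kind (b) in (\ref{eq:kinds}), we use a construction of J.~Smith.

\begin{lem}\label{lem:Smith}
There is a finite spectrum $C$ with nonzero rational homology whose cohomology is acyclic for all $P^i_j$ of kind \textup{(b)}.
\end{lem}

\begin{proof}
Let $\Lambda=\widetilde H^*\CC P^n$, with basis $y,\dots,y^n$, and put $u=\binom{n+1}{2}$. Smith constructs an idempotent $\epsilon\in\ZZ_{(2)}[\Sigma_u]$ with the following properties \cite[Thms.~C.2.1, C.2.2]{Ravenel}. If $\Lambda'$ is an $n$-dimensional $\FF_2$-vector space, then $\epsilon(\Lambda')^{\otimes u}\ne0$. If $P$ is a nonzero operator on $\Lambda'$ with $P^2=0$, acting on tensor powers as a derivation, then $\epsilon(\Lambda')^{\otimes u}$ is $P$-acyclic.

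Let $C$ be the summand $\epsilon\,\Sigma^\infty(\CC P^n)^{\wedge u}$. Its cohomology is nonzero and lies in even degrees, so its rational homology is nonzero.

Fix $P^i_j$ of kind (b). The Milnor basis elements dual to $\xi_j^r$, for $r<2^{i+1}$, span a sub-Hopf algebra of $\cA$. The classes $y^{2^{i-1}}$ and $y^n$ span a submodule of $\Lambda$ over it. On this submodule $P^i_j$ acts nontrivially, and the elements dual to $\xi_j^r$ with $0<r<2^i$ act trivially. Extend this submodule to a filtration of $\Lambda$ whose other quotients are one dimensional, and let $\Lambda'$ be the associated graded module. Then $P^i_j$ is nonzero on $\Lambda'$ and acts on $(\Lambda')^{\otimes u}$ as a derivation. So $\epsilon(\Lambda')^{\otimes u}$ is acyclic. It is the associated graded module of a filtration of $H^*C$, which is therefore acyclic too.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:line}]
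Suppose first that $H^*(Z_{hU(n)})$ is free over $R$. By Lemmas~\ref{lem:free} and~\ref{lem:Smith}, the cohomology of $M(Z)\wedge C$ is acyclic for all the operations in (\ref{eq:kinds}). As $C$ is connective, $M(Z)\wedge C$ has a $(z-b_0,1)$-line by Lemma~\ref{lem:generic}(2).

By the thick subcategory theorem \cite[Thm.~7]{HopkinsSmith}, the sphere can be obtained from shifts of $C$ by finitely many cofibers and retracts. Fix one way of doing this, and smash it with $M(Z)$. Lemma~\ref{lem:generic}(1) shows that $M(Z)$ has a $(z-b_1,\ell_1)$-line, where $b_1$ and $\ell_1$ depend only on $k$.

For general $Z$, put $Z_0=Z$ and define cofiber sequences of $U(n)$-spectra
$$Z_i\to T_i\to Z_{i+1},$$
where $T_i$ is $(Z_i)_{hU(n)}$ with the trivial action. All of these spectra are $(z-1)$-connected. On the cohomology of homotopy orbits, $Z_i\to T_i$ induces the action map
$$R\otimes H^*\big((Z_i)_{hU(n)}\big)\to H^*\big((Z_i)_{hU(n)}\big).$$
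This is a surjection from a free $R$-module, so its kernel is $H^*((Z_{i+1})_{hU(n)})$. Now $R$ is polynomial on $n$ generators. By Hilbert's syzygy theorem, $H^*((Z_n)_{hU(n)})$ is projective, and being bounded below, it is free.

The first case therefore applies to $T_0,\dots,T_{n-1}$ and $Z_n$. The spectrum $M(Z)$ has a filtration whose quotients are $\Sigma^{-i}M(T_i)$, for $0\le i<n$, and $\Sigma^{-n}M(Z_n)$. Hence it has a $(z-b_1-n,(n+1)\ell_1)$-line.
\end{proof}

\section{The fiber of the iterated suspension}\label{sec:proofs}

We now prove Theorem~\ref{thm:natural}, and then deduce the other results of the introduction. Let $B$ and $W_k$ be the functors of (\ref{eq:BW}).

Each map $P_n\to P_{n-1}$ is a principal fibration, classified by a natural map $P_{n-1}\to\Omega^\infty\Sigma\DD_n$ \cite[Lem.~2.2]{Goodwillie}. The spaces $X_V$ and $\Sigma^{2m}X_V$ are odd spheres, so on them $P_{2^k-1}\simeq P_{2^{k-1}}$. Taking fibers of the iterated suspension gives fiber sequences as in (\ref{eq:tower}), with
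\begin{equation}\label{eq:Ek}
E_k(V)=\fib\big(\DD_n(X_V)\to\Sigma^{-2m}\DD_n(\Sigma^{2m}X_V)\big),\qquad n=2^k.
\end{equation}
We have $W_0\simeq *$, because $P_1=\Omega^\infty\Sigma^\infty$. In the notation of Section~\ref{sec:layers}, the two terms on the right of (\ref{eq:Ek}) are
\begin{equation}\label{eq:terms}
M\big(\Sigma^\infty S^{\CC^n\otimes V}\big)\qquad\text{and}\qquad M\big(\Sigma^{-2m}S^{\CC^n\otimes\RR^m}\wedge\Sigma^\infty S^{\CC^n\otimes V}\big),
\end{equation}
where $U(n)$ acts through $\CC^n$. So $E_k$ is $2n$-polynomial, by (W2). Both terms are $(2n\dim V+2n)$-connected, so $E_k(V)$ is $(\dim V)$-connected.

It remains to verify the hypothesis of Theorem~\ref{thm:tower}. We start with the weight filtration of the source. We have
$$B(V)=\Omega^{2m+2}\Sigma^{2m+2}\big(S^1\wedge S^{\CC\otimes V}\big).$$
May's model \cite{May} therefore gives a natural filtration $*=B_0\subset B_1\subset\cdots$ of $B$, with
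$$(B_r/B_{r-1})(V)\simeq\mathrm{Conf}_r(\RR^{2m+2})_+\wedge_{\Sigma_r}\big(S^1\wedge S^{\CC\otimes V}\big)^{\wedge r}.$$

\begin{lem}\label{lem:cells}
Let $n=2^k$.
\begin{enumerate}
\item For $1\le r\le n$, the functor $\Sigma^\infty B_r/B_{r-1}$ is built by finitely many cofiber sequences from functors $V\mapsto\Sigma^i\Sigma^\infty S^{\CC^r\otimes V}$ with $i\le 2m(n-1)+2n$.
\item There is an equivalence of towers of spectra
$$\Nat(\Sigma^\infty B,F^\bullet E_k)\simeq F^\bullet\Nat(\Sigma^\infty B_n,E_k).$$
\end{enumerate}
\end{lem}

\begin{proof}
The space $\mathrm{Conf}_r(\RR^{2m+2})$ is equivariantly equivalent to a finite free $\Sigma_r$-complex of dimension $(r-1)(2m+1)$ \cite{BlagojevicZiegler}. Its skeletal filtration gives cells as in (1), with $i\le(r-1)(2m+1)+r$. This proves (1).

For (2), each $(B/B_n)(V)$ is $(2(n+1)\dim V)$-connected, so $\Sigma^\infty B/B_n$ is $2n$-negligible. As $F^sE_k$ is $2n$-polynomial, (W3) lets us replace $B$ by $B_n$. By (1) and (W1), the functor $\Sigma^\infty B_n$ is finite. Hence $\Nat(\Sigma^\infty B_n,-)$ commutes with $F^\bullet$.
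\end{proof}

\begin{lem}\label{lem:hypothesis}
There are constants $c_k'$ and $\ell_k$, independent of $m$, such that
$$\pi_1\Nat(\Sigma^\infty B,F^{s+\ell_k}E_k)\to\pi_1\Nat(\Sigma^\infty B,F^sE_k)$$
is zero for all $s\ge m+c_k'$.
\end{lem}

\begin{proof}
For $1\le r\le n$, define $U(n)$-spectra
$$Z_r=\Nat\big(\Sigma^\infty B_r/B_{r-1},\ \Sigma^\infty S^{\CC^n\otimes(-)}\big),\qquad Z_r'=\Sigma^{-2m}S^{\CC^n\otimes\RR^m}\wedge Z_r.$$
By (W1), the spectra
$$\Nat\big(\Sigma^\infty S^{\CC^r\otimes(-)},\ \Sigma^\infty S^{\CC^n\otimes(-)}\big),\qquad 1\le r\le n,$$
are finite. They do not depend on $m$, so we may choose $\beta$, depending only on $k$, such that all of them are $(-\beta-1)$-connected. By Lemma~\ref{lem:cells}(1), the spectra $Z_r$ and $Z_r'$ are finite and $(z-1)$-connected, where
$$z=-(2n-2)m-2n-\beta.$$

Since $\Sigma^\infty B_r/B_{r-1}$ is finite, mapping out of it commutes with the construction $M(-)$. By (\ref{eq:Ek}) and (\ref{eq:terms}),
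$$\Nat(\Sigma^\infty B_r/B_{r-1},E_k)\simeq\fib\big(M(Z_r)\to M(Z_r')\big).$$
So $\Nat(\Sigma^\infty B_n,E_k)$ has a filtration with $2n$ quotients, namely the spectra $M(Z_r)$ and $\Sigma^{-1}M(Z_r')$. By Theorem~\ref{thm:line} and Lemma~\ref{lem:generic}(1), it has a $(z-b-1,2n\ell)$-line.

Put $\ell_k=2n\ell$. By Lemma~\ref{lem:cells}(2), the map in the statement is zero provided that
$$1<(2n-2)s+z-b-1=(2n-2)(s-m)-(2n+\beta+b+1).$$
As $n\ge2$, this holds once $s-m$ exceeds a constant depending only on $k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:natural}]
By Lemma~\ref{lem:hypothesis}, Theorem~\ref{thm:tower} applies with
$$d=2^{K+1},\qquad\sigma=m+\max_{k\le K}c_k',\qquad\ell=\max_{k\le K}\ell_k.$$
The number $c=\max_{k\le K}c_k'+K\ell+K^2d^2$ depends only on $K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
There is a natural fiber sequence
$$\Omega^2P_{2^K}(X_V)\xrightarrow{E^{2m}}\Omega^{2m+2}P_{2^K}(\Sigma^{2m}X_V)\to\Omega W_K(V).$$
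Let $x\colon B\to\Omega W_K$ be the composite of the second map with the canonical map
$$B(V)\to\Omega^{2m+2}P_{2^K}(\Sigma^{2m}X_V).$$
Then $x$ is an element of $\pi_1\Nat(B,W_K)$, so its $2^{m+c}$th power is trivial by Theorem~\ref{thm:natural}. Since $x$ is a loop map, this power is the composite of $x$ with the $2^{m+c}$th power map of $B$. The nullhomotopy provides the lift $\theta$ through $E^{2m}$. Now evaluate at $V=\RR^{a-1}$, where $X_V=S^{2a+1}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:periodic}]
The functor $\Phi_h$ commutes with looping, is insensitive to connective covers, and takes power maps to multiples of the identity \cite{KuhnTel}. Apply it to the square of Theorem~\ref{thm:main}, with $K=h$ and $a=1$. By (\ref{eq:AM}), multiplication by $2^{m+c}$ on $\Phi_h(S^{2m+3})$ factors through $\Sigma^{2m}\Phi_h(S^3)$. The fourth power map on $\Omega^2(S^3\langle3\rangle)$ is null \cite{Cohen}, so multiplication by $4$ is null on $\Phi_h(S^3)$. Hence $2^{m+c+2}$ is null on $\Phi_h(S^{2m+3})$ for every $m\ge0$. As $\Phi_h(S^1)\simeq0$, we may take $c_h=c+1$.
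\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:desuspend}]
The map $S^{2j+1}\to P_n(S^{2j+1})$ is $(2j(n+1)+1)$-connected, so it induces an isomorphism on $\pi_{2j+1+t}$ for $t<2jn$. Choose $K\ge1$ with $2^{K+1}>\lambda$, and put $n=2^K$. For $t\le\lambda a$, the isomorphism holds for both $j=a$ and $j=a+m$. Apply $\pi_{2a+t-1}$ to the square of Theorem~\ref{thm:main}.
\end{proof}

\end{document}
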